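\documentclass{amsart}
\usepackage{amssymb,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbb E}

\begin{document}

\title[Distinct zeros beyond bandwidth one]{More than 84.1\% of the zeros of the Riemann zeta function are distinct}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the lower proportion of distinct zeros of the zeta function is at least $0.8411$. Knausg{\aa}rd proved $0.83900\ldots$ and showed that pair correlation in Montgomery's range cannot give more than $0.84093$ with a regular window. We pass this ceiling with a window of length $\frac{11}{10}$. Its energy contains a sum over primes whose mean square is not known. The proof deals with this sum in three steps. First, a matrix inequality caps the corresponding block of the zero operator, so that a bound in trace norm suffices. Second, an identity of Vaughan's type splits the block into a mollified zeta function and a bilinear term. Third, the former is evaluated with a mollifier of length $T^{4/7-\varepsilon}$, and the latter is bounded by the Cauchy--Schwarz inequality. No computer search is used.
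\end{abstract}

\maketitle

\section{Introduction}

Write $N(T)$ for the number of nontrivial zeros of $\zeta$ with ordinate in $(0,T]$, counted with multiplicity, and $N_d(T)$ for their number without multiplicity. Conjecturally the two are equal. On the Riemann hypothesis, Xu~\cite{Xu} raised the lower bound for $\liminf N_d/N$ from $0.8477$~\cite{CGdL} to $0.85368$. That paper mentions an announced proof of the hypothesis. We have not seen it and do not use it; if it is confirmed, Xu's bound becomes unconditional.

Without the hypothesis, Levinson's method gave $0.639$~\cite{Far} and then $0.70$~\cite{KL}. In 2026 the value $0.83625$ was reached by an argument due to Claude, presented by Alp\"oge and Furman~\cite{AF}, and by another due to Lamzouri~\cite{Lam}; see also~\cite{Wang}. Knausg{\aa}rd used the interaction between neighbouring zeros to obtain $0.83699$~\cite{K1} and then $0.83900$~\cite{K2}. These arguments use pair correlation~\cite{Mon,BGST} with a window of length one. By~\cite[Section~7]{K2}, which follows~\cite[Section~7.2]{AF}, such arguments stay below $0.84093$ for all windows that satisfy a mild regularity condition.

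\begin{theorem}\label{thm:main}
$\displaystyle\liminf_{T\to\infty}\frac{N_d(T)}{N(T)}\ge0.8411$.
\end{theorem}

We prove more. Among the zeros with ordinate in $(0,T]$, let $N_0^s(T)$ count the simple ones on the critical line. Let $N_*(T)$ count, without multiplicity, all others with real part at least $\frac12$.

\begin{theorem}\label{thm:count}
$\displaystyle\liminf_{T\to\infty}\frac{3N_0^s(T)+4N_*(T)}{N(T)}\ge2.6822$.
\end{theorem}

We have $N\ge N_0^s+2N_*$ and $N_d\ge N_0^s+N_*$. So the numerator is at most $N+2N_d$, and Theorem~\ref{thm:main} follows. The numerator is also at most $2N+N_0^s$, whence $\liminf N_0^s/N\ge0.6822$. For this quantity~\cite{K2} has the bound $0.67353$ and the ceiling $0.68185$.

\subsection*{The idea}
A window $f$ turns the zeros at height $T$ into a Hermitian operator $A$, and an upper bound for the energy $\tr A^2$ limits the multiple zeros. The entry of $A$ at $(u,u')$ is a sum over primes near $T^{|u-u'|}$. Its mean square is known for $|u-u'|\le1$. If $f$ lives on $[0,1+\delta]$, the unknown entries lie in the \emph{corner}, the block from $[0,\delta]$ to $[1,1+\delta]$, and in its adjoint.

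For zeros on a lattice with the mean spacing, the corner is essentially unitary and the longer window gains nothing. So it is enough to show that the singular values of the corner are on average well below $1$. This is a first moment, and the first moment of a product is bounded by the mean squares of its factors. Vaughan's identity supplies factors of length at most $T$.

\subsection*{What is new}
\begin{enumerate}
\item \emph{Capping.} In the count of the zeros the corner may be replaced by its projection onto a convex set of approximate contractions (Lemma~\ref{lem:cap}). The energy of the projection has a bound that is linear in the part we cannot evaluate (Lemma~\ref{lem:mult}).
\item \emph{A mollifier inside the operator.} Lemma~\ref{lem:id} is a form of Vaughan's identity~\cite{Vau} that loses no logarithms. Its type~I part is covered by Conrey's mean value theorem~\cite{Con}, which rests on work of Deshouillers and Iwaniec~\cite{DI}. We use the version of Pratt and Robles~\cite{PR}.
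\end{enumerate}
The operator and the count come from~\cite{AF,Lam}. Lemma~\ref{lem:count} restates their inequality; compare the threshold lemma of~\cite{K1,K2}. The logarithmic weights are those of Barban--Vehov and Graham~\cite{Gra}, and we evaluate them by the Fourier method of~\cite[Appendix~D]{GT}.

\subsection*{How far the method goes}
We obtain no cancellation in the bilinear term, and our bound for it worsens as $\delta$ grows. The result falls short of the conjecture, and also of what is known on the Riemann hypothesis. We do not claim that our parameters are optimal.

\subsection*{Organisation}
Section~\ref{sec:ineq} proves the matrix inequalities and Section~\ref{sec:mean} the mean values. Section~\ref{sec:proof} deduces Theorem~\ref{thm:count} from a bound for the bilinear term, which is proved in Section~\ref{sec:bil}.

\section{The inequalities}\label{sec:ineq}

We write $\|X\|$ for the Hilbert--Schmidt norm and $\langle X,Y\rangle=\operatorname{Re}\tr X^*Y$. Let $h(t)=4t-t^2$ on $[0,2]$, with $h=0$ to the left and $h=4$ to the right. Then $h$ is nondecreasing, $h(t)\ge4t-t^2$ everywhere, and $h(t)\le1+2t$ for $t\ge0$.

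\begin{lemma}\label{lem:count}
Let $A,\tilde A$ be Hermitian and of trace class.
\begin{enumerate}
\item[(a)] Suppose that $A=A_1+A_2$, where $A_1\succeq0$ has rank and trace at most $n$ and $A_2$ has at most $n_*$ positive eigenvalues. Then $\tr h(A)\le3n+4n_*$.
\item[(b)] If $\Pi$ is an orthogonal projection and $\Pi A\Pi\succeq\Pi\tilde A\Pi$, then $\tr h(A)\ge4\tr\Pi\tilde A-\|\tilde A\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the min-max principle, in (a) we have $\tr h(A)\le4n_*+\tr h(A_1)$, and in (b) we have $\tr h(A)\ge\tr h(\Pi\tilde A\Pi)$. Now use the two bounds for $h$.
\end{proof}

From now on $\delta=\frac1{10}$. Identify $L^2[1,1+\delta]$ with $E=L^2[0,\delta]$ by translation. Let $S$ be Hermitian and of trace class on $L^2[0,1+\delta]$, with the same diagonal block $G$ on both copies of $E$, and with corner $C$. Let $f$ be bounded above and below by positive constants, and put
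\[
 A=\sqrt f\,S\sqrt f,\quad f_1(v)=f(v),\quad f_2(v)=f(1+v),\quad R(v,v')=f_2(v)f_1(v').
\]
For kernels on $E$ write $\|V\|_R^2=\iint R|V|^2$. Given bounded, positive, invertible operators $G_1,G_2$ on $E$, let $\mathcal K$ be the closed convex set of Hilbert--Schmidt operators $V$ with $\bigl(\begin{smallmatrix}G_1&V^*\\V&G_2\end{smallmatrix}\bigr)\succeq0$. Equivalently $V=G_2^{1/2}V_0G_1^{1/2}$ with a contraction $V_0$. Let $U=G_2^{1/2}U_0G_1^{1/2}$ be the point of $\mathcal K$ nearest to $C$ in $\|\cdot\|_R$. Thus
\begin{equation}\label{eq:proj}
 \langle V-U,C-U\rangle_R\le0\qquad(V\in\mathcal K).
\end{equation}

\begin{lemma}[capping]\label{lem:cap}
Let $\tilde A$ be formed like $A$, with $U,U^*$ in place of $C,C^*$. Then
\[
 \tr h(A)\ge4\tr A-\|\tilde A\|^2-4\sup f\cdot\sum_{i=1,2}\tr(G-G_i)_+ .
\]
\end{lemma}

\begin{proof}
Take a singular value decomposition $G_2^{1/2}f_2(C-U)f_1G_1^{1/2}=\sum\sigma_ie_i(e_i')^*$ with $\sigma_i>0$. In~\eqref{eq:proj} let $V_0$ run through the partial sums of $\sum e_i(e_i')^*$. This gives $\sum\sigma_i\le\sum\sigma_i\operatorname{Re}(e_i^*U_0e_i')<\infty$. Hence $U_0e_i'=e_i$ and $U_0^*e_i=e_i'$, and there are only finitely many $i$.

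Put $x_i=f_1^{-1/2}G_1^{-1/2}e_i'$ in the left copy of $E$ and $y_i=f_2^{-1/2}G_2^{-1/2}e_i$ in the right copy. Let $\Pi$ project onto the orthogonal complement of all $x_i-y_i$. We have $A-\tilde A=\sum\sigma_i(y_ix_i^*+x_iy_i^*)$ and $\Pi x_i=\Pi y_i$, so $\Pi(A-\tilde A)\Pi\succeq0$. The vectors $x_i-y_i$ are annihilated by $\sqrt f\bigl(\begin{smallmatrix}G_1&U^*\\U&G_2\end{smallmatrix}\bigr)\sqrt f$. Therefore $\tr(1-\Pi)\tilde A\le\sup f\cdot\sum_i\tr(G-G_i)_+$. Since $\tr\tilde A=\tr A$, Lemma~\ref{lem:count}(b) finishes the proof.
\end{proof}

Next we choose $G_1$ and $G_2$. Let $\mathsf t_\epsilon$ be translation to the right by $\epsilon$, compressed to $E$. Put
\[
 y(a)=\tfrac{15}{16}e^{-17a}\ \ (a\ge0),\qquad y(a)=\tfrac{15}{16}e^{153a}\ \ (a<0),\qquad m(v,v')=2-y(v-v').
\]

\begin{lemma}[multiplier]\label{lem:mult}
Let $\mathsf p=\sum_qp_q\mathsf t_{\epsilon_q}$ be a finite sum with $\epsilon_q>0$. There are a probability measure $\lambda$ and operators $X_\tau=1+\sum_q\xi_q(\tau)p_q\mathsf t_{\epsilon_q}$, with $|\xi_q|\le\frac52$ and $\int\xi_q\,d\lambda=-1$, such that the following holds. The operators $G_1=\int X_\tau X_\tau^*\,d\lambda$ and $G_2=\int X_\tau^*X_\tau\,d\lambda$ are invertible, and for every square integrable kernel $\mathcal W$,
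\begin{equation}\label{eq:mult}
 \|U\|_R^2\le\langle U,\mathcal W\rangle+\iint\frac{|mRC-\mathcal W|^2}{4(m-1)R}.
\end{equation}
The products under the integral are pointwise.
\end{lemma}

\begin{proof}
Write $y(a)=\int e^{i\tau a}\hat y(\tau)\,d\tau$. Then
\[
 |\hat y(\tau)|=\frac{15}{16}\cdot\frac{170}{2\pi\sqrt{(17^2+\tau^2)(153^2+\tau^2)}},\qquad
 2\varrho:=\int|\hat y|=\frac{75}{16\operatorname{AGM}(1,9)} ,
\]
by Gauss's formula for the arithmetic-geometric mean. As $\operatorname{AGM}(1,9)>3.93$, we have $\varrho<\frac35$. Let $\mathsf M$ be the average of the conjugations by $e^{i\tau v}$ with density $|\hat y|/2\varrho$. This density is a mixture of Gaussians, so $\mathsf M$ multiplies each $\mathsf t_\epsilon$ by a number in $[0,1]$.

Put $X=1-(\mathsf p-\varrho\mathsf M\mathsf p)/(1-\varrho)$ and $X_\tau=e^{i\tau v}Xe^{-i\tau v}$. Let $\lambda$ be the measure that represents the average $(1-\varrho)\sum_{n\ge0}\varrho^n\mathsf M^n$. The claims about $\xi_q$ follow. Moreover $G_1-\varrho\mathsf MG_1=(1-\varrho)XX^*$, and similarly for $G_2$. Since $X-1$ is nilpotent, the $G_i$ are invertible, and $\varrho\mathsf MG_i\preceq G_i$.

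Conjugate each block of $\bigl(\begin{smallmatrix}G_1&U^*\\U&G_2\end{smallmatrix}\bigr)$ by $e^{i\tau v}$, multiply $U$ by the phase of $\hat y(\tau)$, and integrate against $|\hat y|/2$. This shows that the kernel $\frac12y(v-v')U(v,v')$ lies in $\mathcal K$. By~\eqref{eq:proj}, $\langle mU,C-U\rangle_R\ge0$, that is,
\[
 \|U\|_R^2\le\langle U,\mathcal W\rangle+\langle U,mRC-\mathcal W\rangle-\iint(m-1)R|U|^2 .
\]
Complete the square in the last two terms.
\end{proof}

\section{Mean values}\label{sec:mean}

Put $L=\log T$, $N=TL/2\pi$ and $P(n)=\Lambda(n)/L$. We call $\ell(n)=(\log n)/L$ the \emph{size} of $n$. Let $\omega_1$ be the convolution of $\one_{[T,2T]}$ with the Gaussian density of standard deviation $T/L^2$, and let $\omega=\omega_1^2$. For an arithmetic function $F$ put
\[
 K_F(u)=\frac L{2\pi}\sum_n\frac{F(n)}{\sqrt n}\int\omega(t)e^{itL(u-\ell(n))}\,dt ,
\]
and define $K^\circ_F$ with $\omega_1$ in place of $\omega$. Then $K_{F*F'}=K^\circ_F*K^\circ_{F'}$. The term $n$ is negligible unless $|u-\ell(n)|\le L^2/T$. So piecewise Lipschitz functions of $u$ can be moved into the coefficients.

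We say that $F$ has \emph{density} $D_F$ if $\sum_{n>1,\,\ell(n)\in I}|F(n)|^2/n\to\int_ID_F$ for compact intervals $I$. By Plancherel's theorem and the mean value theorem of Montgomery and Vaughan~\cite{MV},
\begin{equation}\label{eq:mv}
 \int_I|K_F|^2,\ \int_I|K^\circ_F|^2\ \le\ \Bigl(\int_ID_F+o(1)\Bigr)N
\end{equation}
for $I\subset[0,1]$, provided that $F(1)=0$ or $0\notin I$. By Mertens' theorem, a sum over $q$ with weight $P(q)/q$ tends to an integral over $\ell(q)$. In particular $P$ has density $\beta$ at size $\beta$.

For longer sums we use the following case of~\cite[Theorem~1.2]{PR}. Fix $\theta'<\frac47$ and a smooth $\Phi$ supported in $[1,2]$. Let $\alpha\ll1/L$, let $a_d=\mu(d)(\vartheta-\ell(d))_+$ with $0<\vartheta\le\theta'$, and let $b_e\ll_\varepsilon e^\varepsilon$ be supported on $e\le T^{\theta'}$. With $x=de/(d,e)^2$ and some $\varepsilon_0>0$,
\begin{multline}\label{eq:PR}
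 \int\zeta(\tfrac12+\alpha+it)\zeta(\tfrac12+\alpha-it)\sum_{d,e}\frac{a_db_e}{\sqrt{de}}\Bigl(\frac ed\Bigr)^{it}\Phi\Bigl(\frac tT\Bigr)dt\\
 =\sum_{d,e}\frac{a_db_e}{[d,e]}\int\Bigl(\frac{\zeta(1+2\alpha)}{x^\alpha}+\frac{\zeta(1-2\alpha)x^\alpha}{(t/2\pi)^{2\alpha}}\Bigr)\Phi\Bigl(\frac tT\Bigr)dt+O(T^{1-\varepsilon_0}).
\end{multline}
A smooth $\psi$ that vanishes beyond $\theta'$ satisfies $\psi(j)=\int\psi''(\vartheta)(\vartheta-j)_+\,d\vartheta$. So by linearity~\eqref{eq:PR} holds for $a_d=\mu(d)\psi(\ell(d))$, with the error multiplied by $\int_0^{\theta'}|\psi''|$.

For a function $w(j,k)$ put
\[
 H[w](n)=\sum_{de=n}\mu(d)\,w(\ell(d),\ell(e)),\qquad c_w=\partial_kw-\partial_jw .
\]

\begin{lemma}\label{lem:mean}
Let $w$ be smooth on $\mathbb R^2$.
\begin{enumerate}
\item[(a)] $H[w]$ has density $\int_0^\beta|c_w(j,\beta-j)|^2\,dj$.
\item[(b)] If $w$ vanishes for $j\ge\theta'$, where $\theta'<\frac47$, then~\eqref{eq:mv} holds for $F=H[w]$ on every compact $I\subset(0,\infty)$.
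\end{enumerate}
Both statements are uniform for $w$ in a compact subset of $C^\infty$.
\end{lemma}

\begin{proof}
Multiplying $w$ by $\psi(j+k)$ multiplies $H[w]$ by $\psi(\ell)$ and $c_w$ by $\psi(j+k)$. So it suffices to compute the full mean squares for compactly supported $w$.

(a) Write $w$ as an integral of $e^{-aj-bk}$ over $a,b\in1+i\mathbb R$ against a rapidly decreasing function. For two such exponentials, with parameters $a,b$ and $a',b'$, the sum of the product of their $H$-values divided by $n$ is an Euler product. It is always $O(L^4)$. For parameters at most $\sqrt L$ it is asymptotic to
\[
 \frac{\zeta(1+\frac{a+a'}L)\,\zeta(1+\frac{b+b'}L)}{\zeta(1+\frac{a+b'}L)\,\zeta(1+\frac{a'+b}L)}
 \sim1+\frac{(a-b)(a'-b')}{(a+a')(b+b')} .
\]
Hence $\sum|H[w](n)|^2/n\to|w(0,0)|^2+\iint_{j,k\ge0}|c_w|^2$.

(b) Write $w(j,k)=\int w_b(j)e^{-b(j+k)}\,db$ over $b\in1+i\mathbb R$, and let $M_b(s)=\sum\mu(d)w_b(\ell(d))d^{-s}$. For $s=\frac12+it$ with $t\asymp T$, Mellin inversion gives
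\[
 \sum_nH[w](n)n^{-s}=\int(\zeta M_b)(s+b/L)\,db ,
\]
up to a negligible residue. Expand the mean square. A translation of $t$ brings the term $(b,b')$ into the form~\eqref{eq:PR}, with $\alpha=z/2L$ and $z=b+\bar b'$. The integrand of the main term is
\[
 \sum_{d,e}\frac{\mu(d)\mu(e)w_b(\ell(d))\bar w_{b'}(\ell(e))}{[d,e]}
 \Bigl(\frac{\zeta(1+2\alpha)}{[d,e]^{2\alpha}}+\frac{\zeta(1-2\alpha)}{(t(d,e)/2\pi)^{2\alpha}}\Bigr).
\]
We evaluate it as in (a). For $w_b=e^{-aj}$ and $\bar w_{b'}=e^{-a'j}$ its limit is
\[
 \frac{(z+a)(z+a')-aa'e^{-z}}{z(z+a+a')}=1+aa'\int_0^\infty\!\!\int_0^1e^{-(a+a')j-z(j+k)}\,dk\,dj .
\]
The case $b=b'$ has $z=1$. It bounds the mean square of the term $b$ by a fixed smooth norm of $w_b$, for $|b|\le\sqrt T$; larger $b$ are trivially negligible. So dominated convergence applies, and the mean square tends to $|w(0,0)|^2+\int_0^\infty\int_0^1|c_w|^2\,dk\,dj$. The weights $\omega^2$ and $\omega_1^2$ are reached by approximation, using~\eqref{eq:PR} also at constant multiples of $T$. Plancherel's theorem gives the claim.
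\end{proof}

Now let $\theta=\frac47$ and $\frac37\le\nu\le\frac37+\delta$. Define
\begin{gather*}
 P_0=\theta^{-1}P\one_{\ell\le\theta},\qquad
 B^0=P+P\one_{\ell>\theta}+H[(j-\theta)_+-2(k-\nu)_+],\\
 B=B^0\one_{\ell\ge3/7},\qquad W=P_0*B,\qquad Z=B+W,\qquad D(\beta)=\frac{\beta^2}\theta+\frac\theta3 .
\end{gather*}

\begin{lemma}[decomposition]\label{lem:id}
After an arbitrarily small smoothing of the weights, and up to an arbitrarily small error, \eqref{eq:mv} holds with the following functions in place of $D_F$.
\begin{enumerate}
\item[(a)] For $P+W$ on $[1,\nu+\theta]$: the function $D(\beta)$.
\item[(b)] For $W$ on $[1-\delta,1]$: the function $D(\beta)-\beta$.
\item[(c)] For $Z$ on $[1-\delta,\nu+\theta]$: the function $D(2\nu+\theta-\beta)+\frac34(1-\beta)_+$.
\item[(d)] For $B$: the function $\beta$ on $[\frac37,\theta]$, and $3\theta+4\nu-3\beta$ on $[\theta,1]$.
\end{enumerate}
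For $\beta\le1$ these functions bound the densities themselves.
\end{lemma}

\begin{proof}
We first argue without smoothing. We have $P=H[k]=H[-j]$. Since $\mu$ inverts the constant function, $H[\phi(j)]*H[\psi(k)]=H[\phi(j)\psi(k)]$. Hence
\[
 Y:=H\bigl[k-\theta^{-1}k\bigl(j-(j-\theta)_+\bigr)+2\theta^{-1}j(k-\nu)_+\bigr]
\]
equals $P+\theta^{-1}P*\bigl(P+H[(j-\theta)_+-2(k-\nu)_+]\bigr)$. Split both factors $P$ at the size $\theta$. At sizes up to $\nu+\theta$, a factor of size above $\theta$ cannot meet a factor of size above $\nu$. So $Y=P+P_0*B^0$ there.

At sizes in $[1,\nu+\theta]$ the cutoff in $B$ has no effect. Thus $P+W=Y$ and $Z=Y+H[(\theta-j)_+-2(k-\nu)_+]$ at these sizes. Both weights vanish for $j\ge\theta$ when $j+k\le\nu+\theta$, as Lemma~\ref{lem:mean}(b) requires.

On $j+k=\beta$ the function $c$ of $Y$ is $(\theta+\beta-2j)/\theta$ for $\beta-\nu<j<\theta$. For $j<\beta-\nu$ it is the same expression with $j$ replaced by $\beta-\nu-j$. So $\int c\,dj=\beta$ and $\int c^2\,dj=D(\beta)$. This gives (a), and (b) for $Y-P$. For $Z$ we add $1$ to $c$ on the first range and $-1$ on the second. The values then fill, uniformly, an interval of length $2$ with centre $(2\nu+\theta-\beta)/\theta$. This gives the first term in (c). For $B^0$ we have
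\begin{equation}\label{eq:cB}
 c=1+\one_{\beta>\theta}-\one_{j>\theta}-2\cdot\one_{k>\nu},
\end{equation}
which gives (d).

It remains to treat the cutoff at sizes $\beta\in[1-\delta,1]$. Apart from negligible prime powers, it changes $W$ and $Z$ only at products of two primes, of sizes $a\le\theta$ and $b<\frac37$. There it subtracts $ab/\theta$, a function of density at most $\frac34(1-\beta)$. Before the subtraction $W=b\min(2a,2\nu)/\theta$, which is at least $ab/\theta$ and at least $\frac32b$. So $|W|$ decreases. Also $B\ge\beta-\theta-2b$ there, so before the subtraction $Z\ge\beta-\theta-b/2>0$. Hence $Z^2$ increases by at most $(ab/\theta)^2$.

For the smoothing fix a small $\eta>0$. Replace $x_+$ by a smooth convex function equal to $0$ for $x\le0$ and to $x-\eta/2$ for $x\ge\eta$. Replace $\nu$ by $\nu+4\eta$, the threshold $\theta$ by $\theta-3\eta$, and the factor $\theta^{-1}$ by $(\theta-\frac52\eta)^{-1}$. The identities for $P+W$ and $Z$ then persist on $[1-\eta,\nu+\theta+\eta]$. Near this range the weights vanish for $j\ge\theta-2\eta$. So Lemma~\ref{lem:mean} applies, and the integrals of the densities change by $O(\eta)$.
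\end{proof}

The final numerical inequalities below are strict. So we fix $\eta$ small enough and suppress it.

\section{Proof of Theorem~\ref{thm:count}}\label{sec:proof}

\emph{The operator.} Write the zeros as $\frac12+i\gamma$ with complex $\gamma$. Let $S$ be the operator on $L^2[0,1+\delta]$ with kernel $S(u-u')$, where
\[
 S(u)=\sum_\gamma\omega(\gamma)e^{i\gamma Lu}
\]
and the sum is with multiplicity. Let $A=\sqrt f\,S\sqrt f\big/\!\int f$. Zeros at distance more than $T/L$ from $[T,2T]$ contribute $o(1)$ in trace norm, and hence to $\tr h(A)$. The remaining zeros with ordinate outside $(T,2T]$ number $o(N)$.

A simple zero on the line gives a positive operator of rank one and trace at most $1$. A multiple zero on the line gives a positive operator of rank one. A pair $\gamma,\bar\gamma$ off the line gives an operator $xy^*+yx^*$, with at most one positive eigenvalue. By Lemma~\ref{lem:count}(a), the increment of $3N_0^s+4N_*$ over $(T,2T]$ is at least $\tr h(A)-o(N)$. After summation over dyadic ranges it therefore suffices to prove that
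\begin{equation}\label{eq:goal}
 \tr h(A)\ge(4-1.3178)N\qquad\text{for large }T .
\end{equation}

The explicit formula~\cite[Theorem~5.12]{IK} gives, up to negligible terms,
\begin{equation}\label{eq:explicit}
 S(u)=K_\infty(u)-K_P(u)-\overline{K_P(-u)} .
\end{equation}
The archimedean term $K_\infty$ is negligible for $|u|>L^2/T$, and its Fourier multiplier is $\omega(t)(1+O(1/L))$ wherever $\omega$ is not negligible. So $\tr A\sim N$, $\int|K_\infty|^2\sim N$, and $C(v,v')=-K_P(1+v-v')$.

Apply Lemma~\ref{lem:mult} with $\mathsf p=\sum_qP(q)q^{-1/2}\mathsf t_{\ell(q)}$. We claim that
\begin{equation}\label{eq:diag}
 \tr(G-G_i)_+=o(N)\qquad(i=1,2).
\end{equation}
Let $\Omega$ be the Fourier multiplier $\omega$ compressed to $E$, so that $0\preceq\Omega\preceq1$. The kernel of the multiplier is concentrated within $L^2/T$ of the diagonal. Its part that crosses an endpoint of $[0,\delta]$ therefore has trace norm $O(L^3)$. By~\eqref{eq:explicit}, $G$ differs from $\Omega-\Omega\mathsf p-\mathsf p^*\Omega$ by $O(N/L+T^{\delta/2}L^3)$ in trace norm. On the other hand
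\[
 G_2\succeq\int X_\tau^*\Omega X_\tau\,d\lambda\succeq\Omega-\Omega\mathsf p-\mathsf p^*\Omega .
\]
The same argument with the factors reversed applies to $G_1$. This proves~\eqref{eq:diag}.

\emph{The window and the constants.} Put $g(v)=0.48\bigl(1-100(v-0.05)^2\bigr)$ for $0\le v\le\delta$, and take
\begin{gather*}
 f_1(v)=g(v)e^{15(v-0.05)},\qquad f_2(v)=g(v)e^{-15(v-0.05)},\\
 f(u)=1.07-(u-0.55)^2\qquad(\delta<u<1).
\end{gather*}
Then $R(v,v')=g(v)g(v')e^{-15(v-v')}$, and integration gives
\begin{gather*}
 r:=\int g^2=0.019488,\qquad\int f>0.99811,\\
 \mathcal E:=\int f^2+\iint_{|u-u'|<1}|u-u'|f(u)f(u')\,du\,du'<0.96071+0.32540=1.28611 .
\end{gather*}
Moreover $\int_0^{\delta-a}g(v)g(v+a)\,dv=r\,p(10a)$, where
\[
 p(x)=(203-135x-220x^2+160x^3-8x^5)/203 .
\]

Let $\phi(a)=(2820/17)^{1/2}(e^{-15a}-e^{-32a})\one_{a\ge0}$, and put $g_s(v)=g(v)\phi(v-s)$ for $s<\delta$. Then
\[
 \chi(v,v'):=\int g_s(v)g_s(v')\,ds=g(v)g(v')\kappa(v-v'),\qquad\kappa(a)=2e^{-15|a|}-\tfrac{15}{16}e^{-32|a|}.
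\]
Thus $\chi=mR$ for $v\ge v'$. For given $s$, in the row $v$ we use Lemma~\ref{lem:id} with $\nu=\frac37+v-s_+$. Then $1+v-v'\le\nu+\theta$ whenever $g_s(v')\ne0$. Define
\[
 \mathcal W(v,v')=\int g_s(v)\,K_W(1+v-v')\,g_s(v')\,ds .
\]

\begin{proposition}[bilinear term]\label{prop:bil}
For large $T$ we have $\langle U,\mathcal W\rangle\le0.565\,rN$.
\end{proposition}

This is proved in Section~\ref{sec:bil}.

\emph{Conclusion.} The kernel $\mathcal W-mRC$ is the average of $mR\,K_P+\chi K_W$ at $\beta=1+v-v'$, taken over $s$ with the weight $g_s(v)g_s(v')/\chi$. By convexity we may bound its mean square for each $s$. For $\beta>1$, Lemma~\ref{lem:id}(a) gives $\chi^2D(\beta)N$. For $\beta<1$ we get $\bigl(m^2R^2\beta+\chi^2(D(\beta)-\beta)\bigr)N$ from part (b), because the supports of $P$ and $W$ meet only at higher prime powers. Since $m^2/(4(m-1))=1+y^2/(4(1-y))$, the integral in~\eqref{eq:mult} is at most
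\[
 N\iint_{v<v'}(1+v-v')R\,dv\,dv'+(J_1+J_2+o(1))\,rN ,
\]
where
\begin{align*}
 J_1&=\int_0^\delta p(10a)\,\frac{e^{-15a}(2-y(a))^2D(1+a)}{4(1-y(a))}\,da<0.106,\\
 J_2&=\int_0^\delta p(10a)\,\frac{e^{15a}(1-a)y(-a)^2+e^{-15a}\kappa(a)^2\bigl(D(1-a)-1+a\bigr)}{4(1-y(-a))}\,da<0.014 .
\end{align*}
Outside the corner and its adjoint we have $|u-u'|\le1$, and \eqref{eq:explicit} and \eqref{eq:mv} apply. With Proposition~\ref{prop:bil} we obtain
\[
 \frac{\|\tilde A\|^2}N\le\frac{\mathcal E+2r\,(0.565+0.106+0.014)}{(\int f)^2}+o(1)<1.31779+o(1).
\]
Lemma~\ref{lem:cap} for the window $f/\!\int f$, together with~\eqref{eq:diag}, now gives~\eqref{eq:goal}. \qed

\section{The bilinear term}\label{sec:bil}

Put $r_0=\iint g_s(v)^2\,dv\,ds=\frac{17}{16}r$, and let $\E$ be the mean for the probability density $g_s(v)^2/r_0$. The variable $v$ has density $g^2/r$, and integration gives
\begin{equation}\label{eq:mom}
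 \E v=0.05,\quad \sigma:=\tfrac12\E v^2=\tfrac12\E(\delta-v)^2<0.0016081,\quad\E\bigl(s_+\min(20v,1)\bigr)>0.01 .
\end{equation}

\emph{Factorisation.} The factor $B$ of $W$ can have size above $1$, so we iterate. In the column $v'$ let $Q$ be the Dirichlet inverse of $1+P_0$, restricted to sizes at most $\delta-v'$; here $1$ is the unit for convolution. Then $(1+P_0)*Q=1+P_1$, where $P_1$ is the part of $P_0*Q$ of size above $\delta-v'$. From $Z=(1+P_0)*B$ we get
\[
 W=B*P_1+Z*(1-Q).
\]
Accordingly $K_W(1+v-v')$ is the kernel of $\mathcal B\mathcal P+\mathcal Z\mathcal Q$, where
\begin{gather*}
 \mathcal B(v,u)=K^\circ_B(1+v-u),\qquad\mathcal P(u,v')=K^\circ_{P_1}(u-v'),\\
 \mathcal Z(v,u)=K^\circ_Z(1+v-u),\qquad\mathcal Q(u,v')=K^\circ_{1-Q}(u-v').
\end{gather*}
Up to margins $O(L^2/T)$, the variable $u$ runs over $[\delta,\theta+\delta]$ in the first product. In the second it runs over $[s_+,\delta]$, because $v'\ge s_+$.

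Cut $[\delta,\theta+\delta]$ at $\frac14$, $\frac37$, $\frac37+\frac\delta2$ and $\frac37+\delta$ into intervals $I_1,\dots,I_5$. Let $t(u)=t_l$ on $I_l$, with $t_1>\dots>t_5>0$, and let $t=t_1$ on $[0,\delta]$. Since $U_0$ is a contraction,
\begin{equation}\label{eq:CS}
 \langle U,g_s\mathcal B\mathcal Pg_s\rangle\le\frac12\int\Bigl(\|X_\tau g_s\mathcal B(\theta t)^{-1/2}\|^2+\|(\theta t)^{1/2}\mathcal Pg_sX_\tau\|^2\Bigr)d\lambda .
\end{equation}
All sizes here are at most $1$, so~\eqref{eq:mv} applies.

\emph{The long factor.} Write $B_v$ for the function $B$ of the row $v$. By Lemma~\ref{lem:id}(d) its density at the size $1+v-u$ is
\[
 b(v,s,u)=\begin{cases}\frac37+v+3u-4s_+,&u<\frac37+v,\\ 1+v-u,&\frac37+v<u<\theta+v,\\0,&u>\theta+v.\end{cases}
\]
With $\epsilon=\ell(q)$, the row $v$ of $X_\tau g_s\mathcal B$ has the coefficients
\[
 g_s(v)B_v(n)+\sum_{q\mid n,\ \epsilon\le v}\xi_qP(q)\,g_s(v-\epsilon)B_{v-\epsilon}(n/q).
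\]
We may treat the $q$ as primes that divide $n$ exactly once. Indeed $\sum_{q\mid n}P(q)=\ell(n)$, so by Cauchy--Schwarz the higher prime powers and the $q\le T^{\varepsilon}$ have mean square $O(\varepsilon)$. Repeated larger primes are negligible. For a prime $q\nmid n$ we have
\[
 H[w](qn)=H[w(j,k+\epsilon)-w(j+\epsilon,k)](n).
\]
By~\eqref{eq:cB}, the function $c$ of $n\mapsto B(qn)$ is therefore
\begin{equation}\label{eq:ann}
 \one_{\theta-\epsilon<j<\theta}-2\cdot\one_{\nu-\epsilon<k<\nu},
\end{equation}
and its density is at most $5\epsilon$. Expand the square of the row and integrate over $v,s,\tau$. Besides the main term there are three kinds of terms.

\begin{itemize}
\item \emph{One prime.} Since $\int\xi_q\,d\lambda=-1$, these terms are negative multiples of the correlation of $B_v(qn)$ with $B_{v-\epsilon}(n)$. The latter function has the parameter $\nu-\epsilon$. So its function~\eqref{eq:cB} is nonnegative on the first strip in~\eqref{eq:ann} and nonpositive on the second. By Lemma~\ref{lem:mean}(a), polarised, these terms are at most $o(1)$.
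\item \emph{Two equal primes.} Relative to $r_0$, their density is at most $\frac{25}4\E\bigl(\frac12(\delta-v)^2b(v,0,u)\bigr)$. As $b(v,0,u)$ increases with $v$, this is at most $\frac{25}4\sigma\,\E b(v,0,u)\le0.0101\,\E b(v,0,u)$.
\item \emph{Two different primes.} We bound the correlation of $g_s(v-\epsilon)B_{v-\epsilon}(q'n)$ and $g_s(v-\epsilon')B_{v-\epsilon'}(qn)$ by the mean of their mean squares. After renaming $v-\epsilon$ as $v$, the density is at most
\[
 \tfrac{25}4\,\E\int_0^{\delta-v}\!\!\int_0^{v+\epsilon}5\epsilon'\,d\epsilon'\,d\epsilon=\tfrac{125}{24}\,\E(\delta^3-v^3)<0.004 .
\]
\end{itemize}
So the first norm in~\eqref{eq:CS}, integrated over $s$ and $\tau$, is at most $\theta^{-1}r_0N\bigl(\sum_l\mathsf b_l/t_l+o(1)\bigr)$, where
\[
 \mathsf b_l=\E\int_{I_l}\bigl(b(v,s,u)+0.0101\,b(v,0,u)+0.004\bigr)\,du .
\]

\emph{The short factor.} The column $v$ of $(1+\mathsf p/\theta)^{-1}g_sX_\tau$ has coefficients $F=F_0+F_1+\cdots$, supported on sizes at most $\delta-v$, where $F_i$ has degree $i$ in $P$. The column $v$ of $\mathcal Pg_sX_\tau$ has the coefficients $P_0*F$, restricted to sizes above $\delta-v$. Here
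\[
 F_0=g_s(v),\qquad F_1(q)=P(q)\bigl(\xi_qg_s(v+\epsilon)-g_s(v)/\theta\bigr).
\]
For $i\ge2$, $|F_i|$ is at most $M_i=4.25\,\theta^{1-i}P^{*i}$ times an average of values of $g_s$, with weights independent of $s$.

We have $\sum_{\ell(n)\le x}P^{*i}(n)^2/n\to i!\,x^{2i}/(2i)!$. Different degrees are orthogonal, up to negligible prime powers. The sums over $i$ below converge uniformly in $T$, because $P^{*i}(n)\le\ell(n)^i$ and $\sum_{\ell(q)\le\delta}P(q)/q\to\delta$.

Let $\gamma_i$ be the limit superior of $r_0^{-1}\iiint\sum_n|F_i(n)|^2n^{-1}\,dv\,ds\,d\lambda$. Using $\int\xi_q\,d\lambda=-1$ and $2xy\le x^2+y^2$ for $i=1$, we find
\[
 \gamma_1\le(\theta^{-2}+2\theta^{-1}+\tfrac{25}4)\sigma<0.02061,\qquad
 \gamma_i\le\frac{0.48^2\delta}r\cdot\frac{4.25^2\,i!\,\delta^{2i}}{\theta^{2i-2}(2i+1)!}\quad(i\ge2).
\]
So $\sum_{i\ge2}\gamma_i<0.00011$ and $\sum_{i\ge2}(i+1)\gamma_i<0.00034$.

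A value of $P_0*F_i$ is a sum of at most $i+1$ terms. For $i=1$ there are two terms only if both primes have size at most $\delta$. If the prime of $P_0$ has size $a$, then $u\ge a$ and so $t(u)\le t(a)$. Hence the degrees $i\ge1$ contribute to $\|t^{1/2}\mathcal Pg_sX_\tau\|^2$, after integration, at most
\[
 0.021\,\theta^{-2}r_0N\Bigl(\int_0^\theta t(a)\,a\,da+\tfrac12t_1\delta^2\Bigr).
\]
So the second norm in~\eqref{eq:CS}, integrated, is at most $\theta^{-1}r_0N\bigl(\sum_lt_l\mathsf a_l+o(1)\bigr)$, where
\[
 \mathsf a_l=\E\int_{I_l}(u-v)\one_{u-v<\theta}\,du+0.021\Bigl(\int_{I_l}u\one_{u<\theta}\,du+\delta^2\one_{l=1}\Bigr).
\]

The following upper bounds use~\eqref{eq:mom} for the term $-4s_+$ when $l\le3$, and drop that term when $l=4$.
\begin{center}
\begin{tabular}{cccccc}\toprule
$l$&1&2&3&4&5\\\midrule
$\mathsf a_l$&0.01952&0.05294&0.02066&0.02321&0.04889\\
$\mathsf b_l$&0.14666&0.26350&0.07637&0.04398&0.04549\\\bottomrule
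\end{tabular}
\end{center}
Take $t_l=(\mathsf b_l/\mathsf a_l)^{1/2}$ with the values of the table. These numbers decrease, and $\sum(\mathsf a_l\mathsf b_l)^{1/2}<0.2905$. Therefore, for large $T$,
\begin{equation}\label{eq:main}
 \int\langle U,g_s\mathcal B\mathcal Pg_s\rangle\,ds\le0.5084\,r_0N .
\end{equation}

\emph{The second product.} Here $\mathcal Z$ has sizes above $1$, and we must keep $G_2$ away from it. By Lemma~\ref{lem:id}(c), \eqref{eq:mom} and $D(\frac37)>0.5119$,
\begin{equation}\label{eq:Z}
 \frac1{r_0N}\int\|g_s\mathcal Z\|^2ds\le\E\int_{s_+}^\delta\bigl(D(\tfrac37+v+u)+\tfrac34(u-v)_+\bigr)du+o(1)<0.0644 .
\end{equation}

Let $\Pi$ be the projection of $L^2(\mathbb R)$ onto the frequencies $Lt$ with $t$ within $2T/L$ of $[T,2T]$. Extend $G_2$ by the identity. We may replace $g_s\mathcal Z$ by $\Pi g_s\mathcal Z$. To see this, remove the $T^{-1/2}$-neighbourhoods of $v=0,s,\delta$ by a smooth cutoff. What is left lies in the range of $\Pi$, up to a negligible error. Trivially $\mathcal Z\ll T^{0.55+\varepsilon}$, so the part removed has squared norm $O(T^{0.6+\varepsilon})$, while $G_2$ has operator norm $O(T^{0.1})$.

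Put $\Xi=G_1^{1/2}g_s\mathcal Q^*\mathcal Qg_sG_1^{1/2}$. The operators $G_2^{1/2}\Pi G_2^{1/2}$ and $\Pi G_2\Pi$ have the same nonzero spectrum. Hence
\begin{align}
 |\langle U,\Pi g_s\mathcal Z\mathcal Qg_s\rangle|^2
 &\le\|g_s\mathcal Z\|^2\,\tr\bigl(\Xi\,U_0^*G_2^{1/2}\Pi G_2^{1/2}U_0\bigr)\notag\\
 &\le\|g_s\mathcal Z\|^2\bigl(\tr\Xi+\|\Xi\|\,\|\Pi(G_2-1)\|\bigr).\label{eq:hold}
\end{align}
The column $v$ of $\mathcal Qg_sX_\tau$ has the coefficients $g_s(v)P/\theta-\sum_{i\ge2}F_i$, on sizes at most $\delta-v$. So
\[
 \int\tr\Xi\,ds\le(\theta^{-2}\sigma+0.00011)\,r_0N .
\]

The other two norms in~\eqref{eq:hold} involve translations by $\ell(n)-\ell(n')$ with $n,n'\le T^\delta$. The corresponding frequencies $\log(n/n')$ are $\gg T^{-2\delta}$ apart, so by~\cite{MV} only diagonal terms count. The parts of $G_2-1$ of degrees one and two give
\[
 \|\Pi(G_2-1)\|^2\le\bigl(\tfrac13\delta^2+2(\tfrac{25}8\delta^2)^2+o(1)\bigr)\delta N<0.0728^2\,\delta N .
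\]
Next, $\|\Xi\|\le\int\|\mathcal Qg_sX_\tau\|_4^2\,d\lambda$, where $\|X\|_4^2=\|XX^*\|$. We use the triangle inequality for $\|\cdot\|_4$, in units of $(\delta N)^{1/4}\sup g_s$. In degree one, each of the two pairings of four primes gives $\int_0^\delta(v^2/2)^2dv=\delta^5/20$. So this degree contributes $10^{-1/4}\delta/\theta<0.0985$. A degree $i\ge2$ contributes at most
\[
 \Bigl(\sum_n\frac{(M_i\one_{\ell\le\delta})^{*2}(n)^2}n\Bigr)^{1/4}\le\frac{4.25\,\theta^{1-i}\delta^i}{((2i)!)^{1/4}}+o(1),
\]
since a product of $2i$ primes has $\binom{2i}i$ relevant factorisations. These bounds add up to less than $0.0364$. Thus $\|\Xi\|\le0.135^2(\delta N)^{1/2}\sup g_s^2$.

Finally $\phi^2$ is unimodal, with integral $\frac{17}{16}$ and maximum less than $12.3$. So $\int\sup g_s^2\,ds\le0.48^2(\frac{17}{16}+1.23)$. Altogether the last factor in~\eqref{eq:hold} has integral at most $0.00843\,r_0N$. By~\eqref{eq:Z} and Cauchy--Schwarz in $s$, the second product contributes at most $0.02331\,r_0N$. Adding~\eqref{eq:main} gives
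\[
 \langle U,\mathcal W\rangle\le\tfrac{17}{16}(0.5084+0.02331)\,rN<0.565\,rN .
\]
This proves Proposition~\ref{prop:bil}. \qed

\section{Verification and nature of this work}

The only deep analytic input is~\eqref{eq:PR}. Each numerical inequality in the proof concerns an explicit series or an explicit integral of elementary functions. They were evaluated by hand, by expansion and quadrature, and nothing has been checked by machine. For comparison, the values before rounding are approximately
\begin{gather*}
 \int f=0.998111,\qquad\mathcal E=1.286104,\qquad J_1=0.1058,\qquad J_2=0.0139,\\
 \E(v-0.05)_+=0.011392,\qquad\E\bigl(s_+\min(20v,1)\bigr)=0.0101 .
\end{gather*}

\begin{thebibliography}{99}
\bibitem{AF} L. Alp\"oge and R. Furman, \emph{More than two thirds of the zeta zeros are simple and on the critical line}, arXiv:2608.13637.
\bibitem{BGST} S. Baluyot, D. Goldston, A. Suriajaya and C. Turnage-Butterbaugh, \emph{An unconditional Montgomery theorem for pair correlation of zeros of the Riemann zeta-function}, Acta Arith. 214 (2024).
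\bibitem{CGdL} A. Chirre, F. Gon\c calves and D. de Laat, \emph{Pair correlation estimates for the zeros of the zeta function via semidefinite programming}, Adv. Math. 361 (2020).
\bibitem{Con} J. B. Conrey, \emph{More than two fifths of the zeros of the Riemann zeta function are on the critical line}, J. Reine Angew. Math. 399 (1989).
\bibitem{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Power mean-values for Dirichlet's polynomials and the Riemann zeta-function, II}, Acta Arith. 43 (1984).
\bibitem{Far} D. W. Farmer, \emph{Counting distinct zeros of the Riemann zeta-function}, Electron. J. Combin. 2 (1995).
\bibitem{Gra} S. Graham, \emph{An asymptotic estimate related to Selberg's sieve}, J. Number Theory 10 (1978).
\bibitem{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
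\bibitem{KL} H. Ki and Y. Lee, \emph{Zeros of the derivatives of the Riemann zeta-function}, Funct. Approx. Comment. Math. 47 (2012).
\bibitem{K1} K. M. Knausg{\aa}rd, \emph{More than 83.69\% of the zeros of the Riemann zeta function are distinct}, arXiv:2609.33043.
\bibitem{K2} K. M. Knausg{\aa}rd, \emph{More than 83.9\% of the zeros of the Riemann zeta function are distinct and more than 67.35\% are simple and on the critical line}, arXiv:2610.08965.
\bibitem{Lam} Y. Lamzouri, \emph{A new proof that more than $2/3$ of the zeros of the Riemann zeta function are simple and on the critical line}, arXiv:2609.02882.
\bibitem{Mon} H. L. Montgomery, \emph{The pair correlation of zeros of the zeta function}, Proc. Sympos. Pure Math. 24 (1973).
\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. (2) 8 (1974).
\bibitem{PR} K. Pratt and N. Robles, \emph{Perturbed moments and a longer mollifier for critical zeros of $\zeta$}, Res. Number Theory 4 (2018); arXiv:1706.04593.
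\bibitem{Vau} R. C. Vaughan, \emph{Sommes trigonom\'etriques sur les nombres premiers}, C. R. Acad. Sci. Paris S\'er. A 285 (1977).
\bibitem{Wang} B. Wang, \emph{Proportions of the non-trivial zeros of the Riemann zeta function}, arXiv:2609.24167.
\bibitem{Xu} Y. Xu, \emph{Simple zeros of the Riemann zeta-function: a local multiplicity test and long mixed moments}, arXiv:2611.34546.
\end{thebibliography}

\end{document}
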